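\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Autf}{Autf}
\DeclareMathOperator{\id}{id}

\title{G-compactness in NSOP$_{n}$ and NSOP theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
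We study Lascar strong types in theories without order properties. We prove that if a theory is NSOP$_{n}$ for some $n$, then its Lascar strong types over any set have diameter at most $2$. It follows that such a theory is hereditarily G-compact. We also construct a countable theory without the strict order property which is not G-compact.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lascar strong types are what one amalgamates, in place of types, when the base is not a model. Two tuples have the same Lascar strong type if they can be joined by finitely many steps, each of which preserves the type over some model. A theory is \emph{G-compact} if the number of steps needed is bounded. In that case Lascar strong types coincide with Kim--Pillay types and the Lascar group is a compact Hausdorff group. The notion goes back to Lascar \cite{Las}, and the first theory in which it fails was built from circular orders in \cite{CLPZ}. On the positive side, the number of steps is known to be bounded in simple theories \cite{KP,Kim}, over extension bases in NTP$_{2}$ theories \cite{BYC,Si}, in amenable theories \cite{HKP}, and, by a theorem of Dobrowolski, Kim and Ramsey \cite{DKR}, in NSOP$_{1}$ theories with the existence axiom.

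Each of these results draws on non-forking extensions or invariant measures over the base. They leave open whether a failure of G-compactness must come from an order. The relationship between the two was taken up by Rzepecki \cite{Rz}, who called a theory \emph{hereditarily G-compact} if everything it interprets is G-compact, and proved that no infinite linear order has this property. He pointed out two difficulties: there was no evident way of proving hereditary G-compactness beyond the known classes, even in concrete examples, and it appeared hard to refute it for even one theory without the strict order property. The natural testing ground is Shelah's hierarchy of NSOP$_{n}$ theories \cite{Sh}. Its first three levels coincide, by theorems of Mutchnik \cite{Mu1} and Chernikov \cite{Ch}, but from NSOP$_{4}$ onwards Kim-independence need not satisfy the independence theorem, even over models. Moreover, non-forking extensions may fail to exist already at the first level \cite{Mu2}.

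We settle the question of G-compactness both for this hierarchy and for NSOP. If $T$ is NSOP$_{n}$ for some $n$, then any two tuples with the same Lascar strong type over a set are at Lascar distance at most $2$ over that set (Theorem \ref{main}). Nothing is assumed about the set or about forking, and the bound is optimal already for simple theories. Hence every NSOP$_{n}$ theory is hereditarily G-compact, and its definable groups satisfy $G^{00}_{A}=G^{000}_{A}$. On the other hand, there is a countable NSOP theory which is not G-compact (Theorem \ref{example}).

The starting point is the idea, from \cite[Subsection 2.3]{DKR}, of moving a problem over a set to suitably chosen models by an extremal argument in the fundamental order of Lascar and Poizat \cite{LP}. There it is applied to a single Morley sequence, in order to reach Kim's lemma over a model. We have neither Morley sequences nor Kim's lemma, and we apply it instead to a maximal family of types. The resulting families, which we call \emph{frames}, are copies of Hrushovski's core \cite{Hr} (see also \cite{KNS}), and Section \ref{sec:frames} is a self-contained account of the part of his theory that we need. The new step is an amalgamation property for frames, Proposition \ref{amalgam}. We show that if it fails, then models of a fixed size carry an invariant partial order with arbitrarily long chains, and NSOP$_{n}$ forbids this.

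The final section, which does not depend on Sections \ref{sec:frames} and \ref{sec:main}, contains the NSOP example. Its Lascar distances come from a circle, as in \cite{CLPZ}. The circle is visible only through a sequence of discrete approximations, whose errors are arranged so that no definable partial order has an infinite chain. We close with two questions.

\section{Lascar distance and the fundamental order}

Let $T$ be a complete theory in a possibly many-sorted language $\mathcal{L}$, with monster model $\MM$. \emph{Small} means of size below the degree of saturation and homogeneity of $\MM$, which we take to be a sufficiently large strong limit cardinal. A \emph{model} is a small elementary submodel of $\MM$. Tuples, parameter sets and index sets are small.

\subsection{Lascar strong types}

\begin{defn}
Let $A$ be a set.
\begin{enumerate}
\item The \emph{Lascar distance} $d_{A}(a,b)$ is the least $r$ for which there are $a=a_{0},\ldots,a_{r}=b$ and models $M_{i}\supseteq A$ with $a_{i}\equiv_{M_{i}}a_{i+1}$ for $i<r$. If there is such an $r$, we write $a\equiv^{L}_{A}b$. We omit $A$ when it is empty.
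\item $\Autf(\MM)$ is the group generated by the automorphisms that fix some model pointwise. Its orbits are the classes of $\equiv^{L}$.
\item $T$ is \emph{G-compact} if there is $r<\omega$ such that $a\equiv^{L}b$ implies $d(a,b)\leq r$ for all tuples $a,b$.
\item $T$ is \emph{hereditarily G-compact} if every structure interpretable with parameters in a model of $T$ has a G-compact theory.
\end{enumerate}
\end{defn}

See \cite{CLPZ,Rz} for equivalent forms of (3). The variant of $d_{A}$ defined by indiscernible sequences lies between $d_{A}$ and $2d_{A}$.

\subsection{Order properties}

\begin{defn}
\begin{enumerate}
\item For $n\geq 3$, $T$ has SOP$_{n}$ if there are a formula $\varphi(y,y')$ and tuples $\langle a_{i}:i<\omega\rangle$ such that $\models\varphi(a_{i},a_{j})$ for all $i<j$, while
$$
\varphi(y_{0},y_{1})\wedge\varphi(y_{1},y_{2})\wedge\dots\wedge\varphi(y_{n-1},y_{0})
$$
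is inconsistent. Otherwise $T$ is NSOP$_{n}$.
\item $T$ has the \emph{strict order property} if there are $\varphi(z;y)$ and $\langle a_{i}:i<\omega\rangle$ with $\varphi(\MM;a_{i})\subsetneq\varphi(\MM;a_{i+1})$ for all $i$. Otherwise $T$ is NSOP.
\end{enumerate}
\end{defn}

Simple and NSOP$_{1}$ theories are NSOP$_{3}$, and NSOP$_{n}$ implies both NSOP$_{n+1}$ and NSOP. These properties are preserved by naming parameters and by interpretation.

\begin{fact}\cite{Lach}\label{onevar}
If $T$ has the strict order property, then it is witnessed by a formula $\varphi(z;y)$ in which $z$ is a single variable.
\end{fact}

We will use NSOP$_{n}$ only through the following standard consequence.

\begin{lem}\label{nochains}
Suppose $T$ is NSOP$_{n}$ and $\lambda\geq|T|$. An $\Aut(\MM)$-invariant strict partial order on tuples of length $\lambda$ has no increasing sequence of length $(2^{2^{\lambda}})^{+}$.
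\end{lem}

\begin{proof}
By Erd\H{o}s--Rado, such a sequence has an infinite subsequence whose increasing pairs all realize one complete type $\pi(y,y')$. By NSOP$_{n}$ and compactness, $\pi(y_{0},y_{1})\cup\dots\cup\pi(y_{n-1},y_{0})$ is consistent. A realization is a cycle in the order.
\end{proof}

\subsection{Transfer between models}

\textbf{Until the end of Section \ref{sec:main} we fix a cardinal $\kappa\geq|T|$ and a tuple $x$ with $\kappa$ variables of each sort.} Every model of size at most $\kappa$ is then enumerated, with repetitions, by an $x$-tuple. We do not distinguish such a tuple from the model it enumerates. We write $S(M)$ for the space of types in $x$ over $M$.

An \emph{$I$-family over $M$} is a tuple $\bar p=(p_{i})_{i\in I}$ from $S(M)$. We allow $M=\MM$, and then call the family \emph{global}. We write $\bar p|N$ for the restriction to $N\prec M$, and $\bar p\supseteq\bar q$ if $\bar q$ is such a restriction. Concatenation is written $(\bar p,\bar q)$. For a map $k:I'\to I$, we put $\bar pk=(p_{k(i)})_{i\in I'}$.

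\begin{defn}
An \emph{$I$-formula} $\theta(\bar x;y)$ is a Boolean combination of $\mathcal{L}$-formulas of the forms $\varphi(x_{i};y)$, for $i\in I$, and $\chi(y)$. Given an $I$-family $\bar p$ over $M$ and $m\in M$, we evaluate $\theta(\bar p;m)$ by reading $\varphi(x_{i};y)$ as ``$\varphi(x;m)\in p_{i}$'' and $\chi(y)$ as ``$\models\chi(m)$''. The \emph{class} of $\bar p$ is
$$
\Cl(\bar p)=\{\theta(\bar x;y):\theta(\bar p;m)\text{ holds for some }m\in M\}.
$$
For $I$-families over possibly different models, $\bar p\sq\bar q$ means $\Cl(\bar p)\subseteq\Cl(\bar q)$.
\end{defn}

\begin{rem}\label{basic}
We use the first two of these observations without comment.
\begin{enumerate}
\item Automorphisms preserve classes, and $\bar p|N\sq\bar p$.
\item If $\bar p\sq\bar q$, then $\bar pk\sq\bar qk$ for every map $k$. So entries may be permuted, repeated or deleted on both sides of $\sq$.
\item If $\bar p\sq\bar q$ and $q_{i}=q_{j}$, then $p_{i}=p_{j}$.
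\item If $(p,p')\sq(\tp(a/N),\tp(b/N))$, then there are $a'\models p$ and $b'\models p'$ with $a'b'\equiv ab$.
\end{enumerate}
For (3), consider the formulas $\varphi(x_{i};y)\wedge\neg\varphi(x_{j};y)$. For (4), note that if $\delta\in\tp(ab)$, then no formula
$$
\varphi(x_{0};y)\wedge\psi(x_{1};y)\wedge\neg\exists xx'\,\bigl(\varphi(x;y)\wedge\psi(x';y)\wedge\delta(x,x')\bigr)
$$
lies in the class of $(\tp(a/N),\tp(b/N))$, and apply compactness.
\end{rem}

If $e\equiv e'$ enumerate models and $\bar r$ is a family over $e$, then $\bar r^{e'}$ denotes its image under the elementary map $e\mapsto e'$.

\begin{lem}\label{transfer}
Let $M,N$ be models and $\bar p$ a family over $M$, possibly empty.
\begin{enumerate}
\item If $(\bar q,\bar r)$ is a family over $N$ and $\bar p\sq\bar q$, then there is a global family $(\bar p',\bar r')\sq(\bar q,\bar r)$ with $\bar p'\supseteq\bar p$.
\item Suppose $\bar q$ is global, $e$ is an $x$-tuple enumerating a model, and
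$$
(\bar p,\tp(e'/M))\sq(\bar q|N,\tp(e/N)).
$$
Then there is a global family $\bar p'\sq\bar q$ with $\bar p'\supseteq\bar p$ and $\bar p'|e'=(\bar q|e)^{e'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the following requirements on a sort-preserving map $\sigma:\MM\to N$:
\begin{enumerate}[(a)]
\item $\models\chi(\sigma m)$, for each $\chi$ and $m\in\MM$ such that $\models\chi(m)$;
\item $\theta(\bar q;\sigma m)$, for each $\theta$ and $m\in M$ such that $\theta(\bar p;m)$.
\end{enumerate}
Finitely many of them can be combined into one instance $\theta(\bar p;m)$ of (b) and one instance $\chi(m,m')$ of (a), where $\chi$ includes the equalities among the coordinates of $mm'$. The formula $\theta(\bar x;y)\wedge\exists y'\chi(y,y')$ lies in $\Cl(\bar p)$, hence in $\Cl(\bar q)$, and witnesses in $N$ supply suitable images for $m$ and $m'$. So there is an ultrafilter $\CU$ on the set of maps such that each requirement holds for almost all $\sigma$.

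For $r\in S(N)$, put
$$
r^{\CU}=\{\varphi(x;m):m\in\MM\text{ and }\varphi(x;\sigma m)\in r\text{ for almost all }\sigma\}.
$$
By (a), this is a complete consistent global type. For any family $\bar s$ over $N$, $\theta(\bar s^{\,\CU};m)$ holds if and only if $\theta(\bar s;\sigma m)$ holds for almost all $\sigma$. Hence $(\bar q^{\,\CU},\bar r^{\,\CU})\sq(\bar q,\bar r)$, and $\bar q^{\,\CU}\supseteq\bar p$ by (b).

(2) The hypothesis gives $e'\equiv e$. Use maps $\sigma:\MM\to\MM$, and add to (a) and (b) the requirements that $\sigma$ send each coordinate of $e'$ to the corresponding coordinate of $e$. Finitely many requirements now come from statements $\theta(\bar p;m)$ and $\models\chi(m,m',e')$, where $\chi$ includes the equalities among all the coordinates involved. Let $x_{*}$ be the variable for the last entry. Then $\theta(\bar x;y)\wedge\exists y'\chi(y,y',x_{*})$ lies in the class of $(\bar p,\tp(e'/M))$. So there are $m_{1}\in N$ and $m_{1}'\in\MM$ with $\theta(\bar q;m_{1})$ and $\models\chi(m_{1},m_{1}',e)$, and these requirements can be met. Choose $\CU$ as before and take $\bar p'=\bar q^{\,\CU}$.
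\end{proof}

\begin{defn}
A family $\bar p$ is \emph{minimal} if $\bar q\sq\bar p$ implies $\bar p\sq\bar q$.
\end{defn}

\begin{lem}\label{minimal}
\begin{enumerate}
\item For every family $\bar q$ and every model $M$, there is a minimal $\bar p\sq\bar q$ over $M$.
\item Every subfamily of a minimal family is minimal. Conversely, a family is minimal if its finite subfamilies are.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $C$ is the class of an $I$-family, then $\{\bar p\in S(M)^{I}:\Cl(\bar p)\subseteq C\}$ is closed, and it is non-empty by Lemma \ref{transfer}(1). By compactness every chain of classes has a lower bound, so Zorn's lemma applies.

(2) Suppose $(\bar q,\bar r)$ is minimal and $\bar p\sq\bar q$. After restricting, we may assume these are families over models. By Lemma \ref{transfer}(1), there is $\bar r'$ with $(\bar p,\bar r')\sq(\bar q,\bar r)$. These two classes are then equal, so $\bar q\sq\bar p$. The converse holds because an $I$-formula mentions only finitely many indices.
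\end{proof}

\section{Frames}\label{sec:frames}

In this section $T$ is arbitrary. In the language of \cite{Hr}, the set $J$ below is the core in the variables $x$, frames are its embeddings into type spaces, values come from retractions, and $K$ is its automorphism group. Adjacency is a variant of the Lascar neighbour relation considered there.

Fix a model $M_{0}$ of size at most $\kappa$. By Lemma \ref{minimal}(2) and Zorn's lemma, there is a maximal set $J\subseteq S(M_{0})$ such that the family $\bar o=(j)_{j\in J}$ is minimal.

\begin{defn}
\begin{enumerate}
\item A \emph{frame} is a $J$-family $\bar p\sq\bar o$. Frames are over models unless they are said to be global.
\item $K$ is the set of maps $k:J\to J$ such that $\bar ok$ is a frame.
\item Let $\bar p$ be a frame over $M$, and let $\bar q$ be an $I$-family which is global or over a model containing $M$. A map $k:I\to J$ is a \emph{value of $\bar q$ in $\bar p$} if
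$$
(\bar p,\bar pk)\sq(\bar p,\bar q|M).
$$
\end{enumerate}
\end{defn}

By minimality, all frames have the same class. Thus the entries of a frame $\bar p$ are distinct, the class of $(\bar p,\bar pk)$ depends only on $k$, and $\bar pk$ is a frame exactly when $k\in K$. Restrictions, automorphic images and increasing unions of frames are frames. By Lemma \ref{transfer}(1), every frame extends to a global frame. A family may have several values in the same frame.

\begin{lem}\label{values}
Let $\bar p$ be a frame over $M$.
\begin{enumerate}
\item Every family $\bar q$ over $M$ has a value in $\bar p$.
\item If $k$ is a value of $\bar q$ in $\bar p$ and $\bar r$ is a family over $M$, then $(\bar q,\bar r)$ has a value in $\bar p$ of the form $(k,k')$.
\item The only value of $\bar pk$ in $\bar p$ is $k$.
\item If $\bar q$ is global and $\bar p'\supseteq\bar p$ is a frame, then every value of $\bar q$ in $\bar p$ is a value of $\bar q$ in $\bar p'$.
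\item $K$ is a group under composition, and every value of a frame lies in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a minimal $(\bar p',\bar q')\sq(\bar p,\bar q)$. Since $\bar p'$ is a frame, $\bar o\sq\bar p'$, and Lemma \ref{transfer}(1) gives $\bar q''$ over $M_{0}$ with $(\bar o,\bar q'')\sq(\bar p',\bar q')$. Each $(\bar o,q''_{i})$ is minimal, so $q''_{i}\in J$ by the maximality of $J$. Thus $\bar q''=\bar ok$ for some $k$, and $(\bar p,\bar pk)\sq(\bar o,\bar ok)\sq(\bar p,\bar q)$.

(2) Lemma \ref{transfer}(1) gives $\bar r'$ over $M$ with $(\bar p,\bar pk,\bar r')\sq(\bar p,\bar q,\bar r)$. If $k'$ is a value of $\bar r'$ in $\bar p$, then $(\bar p,\bar pk,\bar pk')\sq(\bar p,\bar pk,\bar r')$.

(3) If $(\bar p,\bar pk')\sq(\bar p,\bar pk)$, then $p_{k'(i)}=p_{k(i)}$ for all $i$ by Remark \ref{basic}(3), so $k'=k$.

(4) If $\bar p'$ is over $M'$, then $(\bar p',\bar p'k)\sq(\bar p,\bar pk)\sq(\bar p,\bar q|M)\sq(\bar p',\bar q|M')$.

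(5) Only the existence of inverses needs proof. Members of $K$ are injective, as the entries of a frame are distinct. Given $k\in K$, let $k'\in K$ be a value of $\bar p$ in the frame $\bar pk$, so that $(\bar pk,\bar pkk')\sq(\bar pk,\bar p)$. By Remark \ref{basic}(3), $p_{k(j)}=p_{kk'k(j)}$ for all $j$, whence $k'k=\id$. So $k'$ is a bijection and $k$ is its inverse.
\end{proof}

\begin{defn}
We call $k,k'\in K$ \emph{adjacent} if, for every frame $\bar p$, there are global frames $\bar q\supseteq\bar pk$ and $\bar q'\supseteq\bar pk'$ which have the same restriction to some model.
\end{defn}

\begin{lem}\label{adjacent}
Suppose the global frames $\bar q,\bar q'$ have the same restriction to some model, and $(k,k')$ is a value of $(\bar q,\bar q')$ in a frame $\bar s$ over $M$. Then $k$ and $k'$ are adjacent.
\end{lem}

\begin{proof}
Let $e$ be an $x$-tuple enumerating a model with $\bar q|e=\bar q'|e$, and let $\bar p$ be a frame over $N$. We have $(\bar pk,\bar pk')\sq(\bar sk,\bar sk')\sq(\bar q|M,\bar q'|M)$. By Lemma \ref{transfer}(1), there is $e'$ with
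$$
(\bar pk,\bar pk',\tp(e'/N))\sq(\bar q|M,\bar q'|M,\tp(e/M)).
$$
Now Lemma \ref{transfer}(2) gives global frames extending $\bar pk$ and $\bar pk'$ with the same restriction to the model $e'$.
\end{proof}

\section{Lascar distance in NSOP$_{n}$ theories}\label{sec:main}

\textbf{Throughout this section, $T$ is NSOP$_{n}$ for some $n\geq3$.}

The next proposition takes the place of the independence theorem. It concerns the frames over a model $e$ that can be amalgamated with a given frame $\bar p$, when $e$ realizes one of the entries of $\bar p$.

\begin{prop}\label{amalgam}
Let $\bar p$ be a frame over $N$, let $l\in J$, and suppose $e\models p_{l}$ enumerates a model. Let $\bar s$ be a frame over $e$, and put
\begin{align*}
Q&=\{\bar q|e:\bar q\supseteq\bar p\text{ is a global frame}\},\\
V&=\{k\in K:k\text{ is a value in }\bar s\text{ of some member of }Q\}.
\end{align*}
If $k\in V$ and $k'$ is adjacent to $k$, then $k'\in V$.
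\end{prop}

\begin{proof}
For a frame $\bar t$, let $\CA(\bar t)$ be the set of global frames that have at least one value in $\bar t$ belonging to $V$. By Lemma \ref{values}(4), $\bar t\subseteq\bar t'$ implies $\CA(\bar t)\subseteq\CA(\bar t')$. Put $\lambda=\kappa+|J|+|K|$. We first check that $Q$ does not depend on the choice of $\bar p$.

\medskip

\noindent\textbf{Claim 1.} Let $\bar t$ be a frame over $N'$ and let $e'\models t_{l}$.
\begin{enumerate}[(a)]
\item If $\bar r\in Q$, then some global frame extends both $\bar t$ and $\bar r^{e'}$.
\item If a global frame $\bar q$ has value $\id$ in $\bar t$, then $\bar q|e'=\bar r^{e'}$ for some $\bar r\in Q$.
\end{enumerate}

\medskip

\noindent\emph{Proof of claim.} (a) Write $\bar r=\bar q|e$ for a global frame $\bar q\supseteq\bar p$. Then
$$
(\bar t,\tp(e'/N'))=(\bar t,t_{l})\sq(\bar p,p_{l})=(\bar q|N,\tp(e/N)),
$$
and Lemma \ref{transfer}(2) applies.

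(b) From $(\bar t,\bar t)\sq(\bar t,\bar q|N')$ we get
$$
(\bar p,\tp(e/N))\sq(\bar t,t_{l})\sq(\bar q|N',t_{l})=(\bar q|N',\tp(e'/N')).
$$
By Lemma \ref{transfer}(2), some global frame extends both $\bar p$ and $(\bar q|e')^{e}$. Hence $(\bar q|e')^{e}\in Q$. \qed

\medskip

The main point is that, however large the model underlying $\bar t$, the set $\CA(\bar t)$ is covered by a set of the same kind coming from a model of size at most $\lambda$.

\medskip

\noindent\textbf{Claim 2.} Every frame $\bar t$ extends to a frame $\bar t'$ whose model has an elementary submodel $M'$ of size at most $\lambda$ with $\CA(\bar t)\subseteq\CA(\bar t'|M')$.

\medskip

\noindent\emph{Proof of claim.} For each $h\in V$, choose $\bar r_{h}\in Q$ having value $h$ in $\bar s$. We well-order $V$ and extend $\bar t$ once for each $h\in V$, taking unions at limits. Suppose we have reached the frame $\bar u\supseteq\bar t$ when $h$ is to be treated. Choose $e_{h}\models(\bar uh)_{l}$. By Claim 1(a), some global frame extends both $\bar uh$ and $\bar r_{h}^{e_{h}}$. Compose it with $h^{-1}$, and restrict to a model containing $e_{h}$ and the model of $\bar u$. This gives the next frame, which extends $\bar u$. At the end we have a frame $\bar t'\supseteq\bar t$ such that
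$$
e_{h}\models(\bar th)_{l}\quad\text{and}\quad\bar t'|e_{h}=(\bar r_{h}h^{-1})^{e_{h}}\qquad\text{for all }h\in V.
$$
Let $M'$ be an elementary submodel of its model, of size at most $\lambda$, containing every $e_{h}$.

Suppose $\bar q\in\CA(\bar t)$, with value $h\in V$ in $\bar t$. Then $\bar q$ has value $\id$ in $\bar th$. By Claim 1(b), $\bar q|e_{h}=\bar r^{e_{h}}$ for some $\bar r\in Q$. By Lemma \ref{values}(2), there is $h'$ with
$$
(\bar s,\bar sh,\bar sh')\sq(\bar s,\bar r_{h},\bar r).
$$
Deleting the middle block shows that $h'\in V$. Deleting the first block and composing the middle one with $h^{-1}$ gives $(\bar s,\bar sh')\sq(\bar r_{h}h^{-1},\bar r)$. So $h'$ is a value of $\bar r$ in the frame $\bar r_{h}h^{-1}$. Moving from $e$ to $e_{h}$, we see that $h'$ is a value of $\bar q$ in $\bar t'|e_{h}$, and hence in $\bar t'|M'$. \qed

\medskip

Now assume, towards a contradiction, that $k\in V$ and $k'\notin V$ are adjacent.

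\medskip

\noindent\textbf{Claim 3.} Every frame $\bar t$ extends to a frame $\bar t'$ with $\CA(\bar t)\subsetneq\CA(\bar t')$.

\medskip

\noindent\emph{Proof of claim.} Take global frames $\bar q\supseteq\bar tk$ and $\bar q'\supseteq\bar tk'$ and a model $M'$, of size at most $\kappa$, with $\bar q|M'=\bar q'|M'$. Let $\bar t'$ be the restriction of $\bar qk^{-1}$ to a model containing $M'$ and the model of $\bar t$. Then $\bar t'\supseteq\bar t$ and $\bar q'|M'=(\bar t'|M')k$, so $\bar q'\in\CA(\bar t'|M')\subseteq\CA(\bar t')$. By Lemma \ref{values}(3), the only value of $\bar q'$ in $\bar t$ is $k'$, so $\bar q'\notin\CA(\bar t)$. \qed

\medskip

Let $\mu=(2^{2^{\lambda}})^{+}$. Apply Claim 3 and then Claim 2 at successor steps, adding at most $\lambda$ elements each time, and take unions at limits. We obtain an increasing chain of frames $\langle\bar t_{\alpha}:\alpha<\mu\rangle$, together with restrictions $\bar u_{\alpha}\subseteq\bar t_{\alpha+1}$ to models of size at most $\lambda$, such that $\CA(\bar t_{\alpha})\subsetneq\CA(\bar u_{\alpha})$. For $\alpha<\beta$ we have
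$$
\CA(\bar u_{\alpha})\subseteq\CA(\bar t_{\beta})\subsetneq\CA(\bar u_{\beta}).
$$

A frame over a model of size at most $\lambda$ is coded by a tuple of length $\lambda$, namely an enumeration of the model followed by a realization of each entry. Order the codes by strict inclusion of the associated sets $\CA$. Automorphisms preserve classes, so $\CA(\sigma\bar u)=\sigma(\CA(\bar u))$ for every $\sigma\in\Aut(\MM)$, and this order is invariant. It has an increasing sequence of length $\mu$, contradicting Lemma \ref{nochains}.
\end{proof}

\begin{thm}\label{main}
Suppose $T$ is NSOP$_{n}$ for some $n$. For every set $A$ and all tuples $a,c$, if $a\equiv^{L}_{A}c$, then $d_{A}(a,c)\leq2$.
\end{thm}

\begin{proof}
Naming $A$, we may assume $A=\emptyset$, and we take $\kappa\geq|T|+|c|$. Fix $g\in\Autf(\MM)$ with $g(c)=a$. Enlarging $c$, and enlarging $a$ to its image under $g$, we may assume $c$ is an $x$-tuple enumerating a model.

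We first place two frames in the position required by Proposition \ref{amalgam}. Let $i\in J$ be a value of $\tp(c/M_{0})$ in $\bar o$. Then $o_{i}$ extends $\tp(c)$, so $\bar o$ has an automorphic image $\bar t$, over a model $N_{0}$, with $c\models t_{i}$. Put $\bar s=g\bar t$ and let $e$ be an $x$-tuple enumerating $gN_{0}$. Note that $a\models s_{i}$. Let $l$ be a value of $\tp(e/N_{0})$ in $\bar t$. Then
$$
(t_{i},t_{l})\sq(\tp(c/N_{0}),\tp(e/N_{0})).
$$
By Remark \ref{basic}(4), there are $c'\models t_{i}$ and $e'\models t_{l}$ with $c'e'\equiv ce$. After applying an automorphism over $N_{0}$, we may assume $c'=c$. Take $h\in\Aut(\MM/c)$ with $h(e')=e$, and put $\bar p=h\bar t$ and $N=hN_{0}$. Now $c\models p_{i}$ and $e\models p_{l}$. Moreover, $gh^{-1}$ sends $\bar p$ to $\bar s$, and it lies in $\Autf(\MM)$ because $h$ fixes the model $c$. Define $V$ from $\bar p,l,e,\bar s$ as in Proposition \ref{amalgam}.

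Write $gh^{-1}=f_{r}\cdots f_{1}$, where each $f_{j}$ fixes a model pointwise. Let $\bar q^{\,0}\supseteq\bar p$ be a global frame, and put $\bar q^{\,j}=f_{j}\bar q^{\,j-1}$ for $1\leq j\leq r$. Then $\bar q^{\,j-1}$ and $\bar q^{\,j}$ agree over the model fixed by $f_{j}$, and $\bar q^{\,r}\supseteq\bar s$. Let $(k_{0},\ldots,k_{r})$ be a value of $(\bar q^{\,0},\ldots,\bar q^{\,r})$ in $\bar s$. We have $k_{0}\in V$ by definition, consecutive terms are adjacent by Lemma \ref{adjacent}, and $k_{r}=\id$ by Lemma \ref{values}(3). Proposition \ref{amalgam} therefore gives $\id\in V$.

So there is a global frame $\bar q\supseteq\bar p$ with $(\bar s,\bar s)\sq(\bar s,\bar q|e)$. Let $b$ realize the restriction of $q_{i}$ to $Ne$. Both $b$ and $c$ realize $p_{i}$, so $d(b,c)\leq1$. Also $(s_{i},s_{i})\sq(\tp(a/e),\tp(b/e))$. By Remark \ref{basic}(4), $ab$ has the same type as some pair of realizations of $s_{i}$, so $d(a,b)\leq1$.
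\end{proof}

\begin{cor}\label{cor}
Suppose $T$ is NSOP$_{n}$ for some $n$.
\begin{enumerate}
\item Over every set, Lascar strong types coincide with Kim--Pillay types.
\item $T$ is hereditarily G-compact.
\item If $G$ is a group definable over $A$, then its smallest $A$-invariant subgroup of bounded index is type-definable over $A$. That is, $G^{000}_{A}=G^{00}_{A}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The relation $d_{A}\leq2$ is type-definable over $A$. (2) NSOP$_{n}$ is preserved by interpretation with parameters. (3) This equality holds in every hereditarily G-compact theory, as Rzepecki \cite{Rz} deduces from \cite[Corollary 3.6]{GN}.
\end{proof}

For example, free amalgamation theories are NSOP$_{4}$ \cite{Co}, so every structure interpretable in a Henson graph has a G-compact theory.

\begin{rem}
The bound $2$ cannot be lowered. Consider the generic two-sorted structure in which each element of the first sort defines a tournament on the second. Its theory is simple. For distinct $u,v$ in the second sort, the pairs $(u,v)$ and $(v,u)$ have the same type. This type has an invariant global extension, so the pairs have the same Lascar strong type. But every element of the first sort distinguishes them, so they have different types over every model.
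\end{rem}

\section{An NSOP theory which is not G-compact}

We now show that NSOP$_{n}$ cannot be weakened to NSOP. Our structures carry a circle-valued function $f_{\infty}(x,y)$ which is additive up to an error of $1$. On a long circle this forces large Lascar distances. The pairs at which the error is extremal tend to form a partial order, so we include only discrete approximations $f_{k}$ to $f_{\infty}$ in the language. The use of metric inequalities to obtain NSOP theories outside the NSOP$_{n}$ hierarchy goes back to Casanovas and Wagner \cite{CW}, and one-point extensions are handled in the manner of Kat\v{e}tov \cite{Kat}. In this section $x,y,z$ denote single points.

\subsection{Systems of approximations}

A \emph{level} is a positive integer. For real $t\geq1$ put $\eps(t)=16^{-t}$. For a sequence of levels $\bar k=(k_{1},\ldots,k_{r})$ with $r\geq2$, put
\begin{align*}
\nu(\bar k)&=\max\Bigl\{k_{1},\ldots,k_{r},\tfrac12(k_{1}+\dots+k_{r})\Bigr\},\\
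B(\bar k)&=r-2+\eps(k_{1})+\dots+\eps(k_{r})-2\eps(\nu(\bar k)).
\end{align*}
Thus $B$ is symmetric, $B(k,l)=|\eps(k)-\eps(l)|<\frac1{16}$, and $1\leq B(k,l,m)<\frac54$.

\begin{lem}\label{glue}
If $\bar k$ and $\bar l$ are non-empty sequences of levels, then
$$
\min_{m\geq1}\bigl(B(\bar k,m)+B(\bar l,m)\bigr)=B(\bar k,\bar l).
$$
\end{lem}

\begin{proof}
Put $\alpha=\nu(\bar k,m)$, $\beta=\nu(\bar l,m)$ and $\gamma=\nu(\bar k,\bar l)$. Then
$$
B(\bar k,m)+B(\bar l,m)-B(\bar k,\bar l)=2\bigl(\eps(m)+\eps(\gamma)-\eps(\alpha)-\eps(\beta)\bigr).
$$
The definition of $\nu$ gives $\alpha,\beta\geq m$ and $\alpha+\beta-m\geq\gamma$. As $\eps$ is convex and decreasing,
$$
\eps(\alpha)+\eps(\beta)\leq\eps(m)+\eps(\alpha+\beta-m)\leq\eps(m)+\eps(\gamma).
$$
For equality, assume by symmetry that $\sum\bar k\leq\sum\bar l$, and take $m=\sum\bar k$. Then $\alpha=m$ and $\beta=\gamma$.
\end{proof}

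\begin{defn}
A \emph{system} on a set $X$ assigns to each level $k$ and each pair of distinct points $x,y$ a number $f_{k}(x,y)=-f_{k}(y,x)\in\eps(k)\ZZ$, in such a way that
\begin{align*}
|f_{k}(x,y)-f_{l}(x,y)|&\leq B(k,l),\\
|f_{k}(x,y)+f_{l}(y,z)+f_{m}(z,x)|&\leq B(k,l,m)
\end{align*}
for all distinct $x,y,z$ and all levels $k,l,m$.
\end{defn}

In a system, $f_{\infty}=\lim_{k}f_{k}$ exists and $|f_{k}-f_{\infty}|\leq\eps(k)$. Put $g=f_{\infty}+1$. For distinct $x,y,z$ we have $|f_{\infty}(x,y)+f_{\infty}(y,z)+f_{\infty}(z,x)|\leq1$, and so $g(x,z)\leq g(x,y)+g(y,z)$.

A \emph{node} is a pair $(x,k)$ consisting of a point and a level. Define
$$
\rho\bigl((x,k),(y,l)\bigr)=
\begin{cases}
B(k,l)&\text{if }x=y,\\
\min_{m}\bigl(f_{m}(x,y)+B(k,l,m)\bigr)&\text{if }x\neq y.
\end{cases}
$$
The minimum is attained at some $m\leq k+l$. Indeed, for $m>k+l$ we have $B(k,l,m)=B(k,l,k+l)+B(k+l,m)$ and $f_{k+l}\leq f_{m}+B(k+l,m)$. The function $\rho$ need not be symmetric or non-negative.

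\begin{lem}\label{triangle}
For all nodes $\alpha,\beta,\gamma$, we have $\rho(\alpha,\gamma)\leq\rho(\alpha,\beta)+\rho(\beta,\gamma)$.
\end{lem}

\begin{proof}
Let $\alpha=(x,k)$, $\beta=(y,l)$ and $\gamma=(z,j)$. If $x=y$ or $y=z$, the inequality is immediate from Lemma \ref{glue}. If $x=z\neq y$, the right side is at least $2-\frac1{16}$ and the left side is below $\frac{1}{16}$. Suppose $x,y,z$ are distinct, and let $m,m'$ attain the two minima on the right. By two applications of Lemma \ref{glue}, there is a level $i$ with
$$
B(k,l,m)+B(l,j,m')\geq B(k,j,m,m')=B(m,m',i)+B(k,j,i).
$$
Since $f_{m}(x,y)+f_{m'}(y,z)+B(m,m',i)\geq f_{i}(x,z)$, the right side is at least $f_{i}(x,z)+B(k,j,i)\geq\rho(\alpha,\gamma)$.
\end{proof}

Call a function $u$ on a set of nodes \emph{admissible} if $u(x,k)\in\eps(k)\ZZ$ and $u(\alpha)-u(\beta)\leq\rho(\alpha,\beta)$ throughout its domain. Putting $f_{k}(x,z)=u(x,k)$ identifies the admissible functions on all nodes with the extensions of the system by a new point $z$. We write $\lfloor t\rfloor_{k}$ for the largest element of $\eps(k)\ZZ$ which is at most $t$.

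\begin{lem}\label{extension}
An admissible function $u$ on a non-empty set $\Omega$ of nodes has a greatest admissible extension $u^{*}$ to all nodes. For $\alpha=(x,k)$, it is given by
$$
u^{*}(\alpha)=\min_{\beta\in\Omega}\lfloor u(\beta)+\rho(\alpha,\beta)\rfloor_{k}.
$$
\end{lem}

\begin{proof}
We first extend $u$ to one new node $(x,k)$. Its value $v\in\eps(k)\ZZ$ must satisfy a set of constraints $|v-w|\leq B(k,\bar l)$. Here either $\bar l=(l)$ and $w=u(x,l)$, or $\bar l=(l,m)$ and $w=u(y,l)+f_{m}(x,y)$ with $y\neq x$. It suffices to find a point of $\eps(k)\ZZ$ between any one lower bound $w-B(k,\bar l)$ and any one upper bound $w'+B(k,\bar l')$, for then the largest of the rounded-up lower bounds will do. By admissibility and Lemma \ref{triangle}, applied with $(x,j)$ as the middle node,
\begin{equation}\tag{$*$}
w-B(j,\bar l)\leq w'+B(j,\bar l')\qquad\text{for every level }j.
\end{equation}
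In particular the two bounds are in the right order. If $\sum\bar l\leq k$, then $\nu(k,\bar l)=k$ and the lower bound itself lies in $\eps(k)\ZZ$. The same goes for the upper bound if $\sum\bar l'\leq k$. Otherwise $\nu(k,\bar l)\geq k+\frac12$, so
$$
B(k,\bar l)-\lim_{j\to\infty}B(j,\bar l)=\eps(k)-2\eps(\nu(k,\bar l))\geq\eps(k)/2,
$$
and likewise for $\bar l'$. Letting $j\to\infty$ in $(*)$, we see that the two bounds are at least $\eps(k)$ apart, as needed.

So some value is allowed at $(x,k)$, and the displayed formula gives the greatest one. By Zorn's lemma, every admissible function extends to all nodes. Therefore $u^{*}$ is the pointwise maximum of the total admissible extensions of $u$, and such a maximum is admissible.
\end{proof}

The next estimate says that there is always a definite amount of slack between distinct points at bounded levels. It is the reason for NSOP.

\begin{lem}\label{gain}
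Suppose $x\neq y$, $k,l\leq L$ and $v\in\eps(l)\ZZ$. Then
$$
\bigl\lfloor v+\rho((x,k),(y,l))\bigr\rfloor_{k}+\frac{\eps(k)}2\ \geq\ v+\frac{\eps(l)}2+g(x,y)+\frac{\eps(L)}2.
$$
\end{lem}

\begin{proof}
Let $m$ attain the minimum defining $\rho$. Since $f_{m}\geq f_{\infty}-\eps(m)$,
$$
\rho((x,k),(y,l))\geq g(x,y)+\eps(k)+\eps(l)-2\eps(\nu(k,l,m)).
$$
If $l+m\leq k$, then $\nu(k,l,m)=k$ and nothing is lost in rounding. The left side is then at least $v+g(x,y)+\eps(l)-\eps(k)/2$, which suffices because $\eps(l)\geq16\eps(k)\geq\eps(k)+\eps(L)$. If $l+m>k$, then $2\eps(\nu(k,l,m))\leq\eps(k)/2$ and rounding loses less than $\eps(k)$. The left side is then at least $v+g(x,y)+\eps(l)$, which again suffices.
\end{proof}

\subsection{The theories $T_{P}$}

Fix an integer $P\geq3$. The language $\mathcal{L}_{P}$ has, for each level $k$, the finitely many binary relations $R_{k,t}$ with $t\in\eps(k)\ZZ/P\ZZ$. A system determines an $\mathcal{L}_{P}$-structure, in which $R_{k,t}(x,y)$ holds when $x\neq y$ and $f_{k}(x,y)$ has residue $t$. We call the system a \emph{lift} of this structure. Let $\CK_{P}$ be the class of structures that have a lift.

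Adding $P(h(x)-h(y))$ to every $f_{k}(x,y)$, where $h$ is integer-valued, turns a lift into another lift. So for any point $c$ there is a lift \emph{normalized at $c$}, meaning that $0\leq f_{1}(x,c)<P$ for all $x\neq c$. This lift can be read off from the relations: $f_{1}(x,y)$ is the only representative of its residue within $\frac54$ of $f_{1}(x,c)-f_{1}(y,c)$, and $f_{k}(x,y)$ is the only one within $\frac1{16}$ of $f_{1}(x,y)$. Thus the normalized lift is unique, and $f_{k}(x,y)$ depends only on the relations of level at most $k$ on $\{c,x,y\}$. Each condition needed for this recipe to produce a lift involves at most four points and finitely many relations. Hence $\CK_{P}$ is axiomatized by universal sentences.

\begin{defn}
$T_{P}$ is the theory of the non-empty structures in $\CK_{P}$ with the following \emph{extension property}. Whenever $X$ is a finite non-empty subset, equipped with a normalized lift, and $u$ is admissible on $X\times\{1,\ldots,L\}$, there is a point $z\notin X$ which \emph{realizes} $u$, in the sense that $f_{k}(x,z)\equiv u(x,k)\pmod P$ for all $x\in X$ and $k\leq L$.
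\end{defn}

The extension property is first-order. Indeed, $\rho$ on $X\times\{1,\ldots,L\}$ depends only on the relations of level at most $2L$, and there are only finitely many $u$ modulo $P$.

\begin{lem}\label{qe}
$T_{P}$ is consistent, complete, and eliminates quantifiers. Every small member of $\CK_{P}$ embeds in its monster model.
\end{lem}

\begin{proof}
By Lemma \ref{extension}, any instance of the extension property in a member of $\CK_{P}$ can be satisfied by adding one point. A union of a chain gives a model. Suppose $X$ is a finite subset of an $\aleph_{0}$-saturated model. By the extension property and saturation, every one-point extension of $X$ in $\CK_{P}$ embeds in the model over $X$. The rest follows by back-and-forth and compactness.
\end{proof}

\begin{prop}\label{nsop}
$T_{P}$ is NSOP.
\end{prop}

\begin{proof}
Suppose not. By Fact \ref{onevar}, there are a formula $\varphi(z;\bar y)$, with $z$ a single variable, and an indiscernible sequence $\langle a_{i}:i\in\mathbb{Q}\rangle$ of finite tuples such that $\varphi(\MM;a_{i})\subsetneq\varphi(\MM;a_{j})$ for $i<j$. After removing repetitions, we can write $a_{i}=cb_{i}$, where $c$ is the constant part and the $b_{i}$ are disjoint from $c$ and from each other. Passing to a final segment and adding an earlier point as a dummy parameter, we may assume $c$ contains a point $c_{0}$.

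Choose $i<j$ and $z\in\varphi(\MM;a_{j})\setminus\varphi(\MM;a_{i})$. By indiscernibility $z\notin c$, and $z$ belongs to at most one of the tuples $b_{i'}$. Decreasing $i$, increasing $j$, and reindexing, we may assume
$$
z\notin a_{0}a_{1},\qquad\models\neg\varphi(z;a_{0})\wedge\varphi(z;a_{1}).
$$
By Lemma \ref{qe}, we may take $\varphi$ quantifier-free, with relations of level at most $L$.

Take the lift of $a_{0}a_{1}z$ normalized at $c_{0}$, and put $w(x,k)=f_{k}(x,z)$. From now on we work with the nodes of $a_{0}a_{1}$. Let $\Gamma=c\times\{1,\ldots,L\}$ and $\Omega_{t}=a_{t}\times\{1,\ldots,L\}$ for $t=0,1$. By the uniqueness of normalized lifts, the isomorphism $a_{0}\mapsto a_{1}$ preserves every $f_{k}$. It therefore identifies the admissible functions on $\Omega_{0}$ extending $w|\Gamma$ with those on $\Omega_{1}$. Call this common set $W$. Say that $u\in W$ is \emph{positive} if the points realizing it over $a_{t}$ satisfy $\varphi(z;a_{t})$. This depends neither on the point nor on $t$. Note that $w|\Omega_{1}$ is positive and $w|\Omega_{0}$ is not. By Lemma \ref{extension}, the restrictions of $(w|\Gamma)^{*}$ to $\Omega_{0}$ and to $\Omega_{1}$ are both equal to the greatest element $u_{\max}$ of $W$.

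Given $u\in W$, regard it as a function on $\Omega_{0}$ and put $Fu=u^{*}|\Omega_{1}\in W$. Some point realizes $u^{*}|(\Omega_{0}\cup\Omega_{1})$, and $\varphi(\MM;a_{0})\subseteq\varphi(\MM;a_{1})$. So if $u$ is positive, then so is $Fu$.

\medskip

\noindent\textbf{Claim.} For every $u\in W$, there is $s$ with $F^{s}u=u_{\max}$.

\medskip

\noindent\emph{Proof of claim.} Call a node \emph{deficient} for $u$ if $u$ is smaller than $u_{\max}$ there. Such a node lies outside $\Gamma$. For nodes outside $\Gamma$, put
$$
H_{u}(x,k)=u(x,k)+\eps(k)/2-g(x,c_{0}).
$$
This respects the identification of $\Omega_{0}$ with $\Omega_{1}$.

Suppose $\alpha=(x,k)\in\Omega_{1}$ is deficient for $Fu$. Choose $\beta=(y,l)\in\Omega_{0}$ with $Fu(\alpha)=\lfloor u(\beta)+\rho(\alpha,\beta)\rfloor_{k}$. If $u(\beta)=u_{\max}(\beta)$, then the admissibility of $(w|\Gamma)^{*}$ gives $u_{\max}(\alpha)\leq Fu(\alpha)$, which is false. So $\beta$ is deficient for $u$. In particular $x\in b_{1}$ and $y\in b_{0}$, so $x,y,c_{0}$ are distinct. Lemma \ref{gain} and the inequality $g(x,c_{0})\leq g(x,y)+g(y,c_{0})$ now give
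$$
H_{Fu}(\alpha)\geq H_{u}(\beta)+\eps(L)/2.
$$
Thus, as long as $F^{s}u$ has a deficient node, the least value of $H_{F^{s}u}$ on its deficient nodes grows by at least $\eps(L)/2$ at each step. This value is bounded by the maximum of $H_{u_{\max}}$, so eventually there are no deficient nodes. \qed

\medskip

Applying the claim to $w|\Omega_{1}$, we find that $u_{\max}$ is positive. Now define $F'$ in the same way as $F$, with the roles of $a_{0}$ and $a_{1}$ exchanged. It preserves the property of not being positive, and the proof of the claim applies to it unchanged. Starting from $w|\Omega_{0}$, we find that $u_{\max}$ is not positive, a contradiction.
\end{proof}

\begin{prop}\label{far}
For each $r\geq1$, the monster model of $T_{4r}$ has points $a\equiv^{L}b$ with $d(a,b)>r$.
\end{prop}

\begin{proof}
Let $D(x,y)$ be the distance from $f_{\infty}(x,y)$ to $4r\ZZ$, which does not depend on the lift, and put $D(x,x)=0$. Then $D(x,z)\leq D(x,y)+D(y,z)+1$. Suppose distinct points $x,y$ have the same type over a model $M$. Neither lies in $M$, and for $z\in M$ the numbers $f_{\infty}(x,z)$ and $f_{\infty}(y,z)$ are congruent modulo $4r$. Hence $D(x,y)\leq1$. It follows that $d(x,y)\leq r$ implies $D(x,y)\leq2r-1$.

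Putting $f_{k}(y_{i},y_{j})=1$ for all $k$ and all $i<j<\omega$ defines a system, since $B(k,l,m)\geq1$. Putting $f_{k}(x_{i},x_{j})=j-i$ for all $k$ and all distinct $i,j\leq2r$ defines another. Embed the two resulting structures in the monster model. By quantifier elimination, $\langle y_{i}:i<\omega\rangle$ is indiscernible and $x_{i}x_{i+1}\equiv y_{0}y_{1}$ for all $i<2r$. So $x_{0}\equiv^{L}x_{2r}$. But $D(x_{0},x_{2r})=2r$, and therefore $d(x_{0},x_{2r})>r$.
\end{proof}

\begin{thm}\label{example}
There is a countable complete NSOP theory which is not G-compact.
\end{thm}

\begin{proof}
Let $T$ have a sort for each $r\geq1$, carrying a model of $T_{4r}$, with no relations between the sorts. By Proposition \ref{far}, the finite Lascar distances in $T$ are unbounded, so $T$ is not G-compact. Every formula is equivalent to a Boolean combination of formulas that each involve only one sort. So if $z$ is a single variable of sort $r$ and $\langle a_{i}:i<\omega\rangle$ is indiscernible, then the sets $\varphi(\MM;a_{i})$ are instances of a single formula of $T_{4r}$. By Proposition \ref{nsop} they do not form a strictly increasing chain, and $T$ is NSOP by Fact \ref{onevar}.
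\end{proof}

By Theorem \ref{main}, the theories $T_{4r}$ with $r\geq2$ have SOP$_{n}$ for every $n$. Our construction depends on having infinitely many levels, which suggests the following.

\begin{quest}
Is every $\aleph_{0}$-categorical NSOP theory G-compact?
\end{quest}

If Lascar distance is measured by indiscernible sequences, Theorem \ref{main} gives the bound $4$, whereas in simple theories the bound is still $2$.

\begin{quest}
Suppose $T$ is NSOP$_{n}$ and $a\equiv^{L}_{A}c$. Is there $b$ such that each of the pairs $(a,b)$ and $(c,b)$ begins an $A$-indiscernible sequence?
\end{quest}

\end{document}
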